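\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\om}{\Omega}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sch}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Large displacements in plane nonlinear elasticity:\\ classical solutions and uniformly positive Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the pure displacement problem for the planar stored-energy function $\frac12|F|^2+h(\det F)$, where $h$ is convex, behaves like $d^{-s}$ with $s>2$ as $d\to0+$, and has power growth of order at least two at infinity. On any smooth domain, we show that the energy of a classical equilibrium, together with the data, bounds all of its derivatives and bounds its Jacobian away from zero, \emph{up to the boundary}. We deduce that every smooth orientation-preserving diffeomorphism between the boundaries of two strictly star-shaped domains extends to a smooth diffeomorphism of the closed domains which solves the Euler--Lagrange equations. The data need be neither small nor symmetric.
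\end{abstract}

\section{Introduction}

The subject of this paper is a planar elastic body whose boundary undergoes a large displacement. The body occupies a bounded smooth domain $\om\subset\R^2$, and a deformation $u$ has energy
\[
I(u)=\int_\om W(\nabla u)\dd x,\qquad W(F)=\tfrac12|F|^2+h(\det F),
\]
where $h$ is convex and $h(d)\to+\infty$ as $d\to0+$. Let $\varphi:\overline\om\to\R^2$ be a smooth orientation-preserving embedding. By a \emph{classical equilibrium} with data $\varphi$ we mean a map $u\in C^\infty(\overline\om;\R^2)$ such that
\begin{equation}\label{el}
\Div DW(\nabla u)=0\ \text{ in }\om,\qquad \det\nabla u>0\ \text{ on }\overline\om,\qquad u=\varphi\ \text{ on }\partial\om .
\end{equation}
By degree theory, such a map is a diffeomorphism of $\overline\om$ onto the closure of $\om^*:=\varphi(\om)$. We ask whether \eqref{el} has a solution when $\varphi$ is far from the identity. Our results are collected in the following table.

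\medskip
\noindent\begin{tabular}{|p{3.4cm}|p{11.2cm}|}\hline
$\om$ and $\varphi$ arbitrary &
$\bullet$ the energy controls $1/\det\nabla u$ and all derivatives of $u$ on $\overline\om$ (Theorem \ref{t:apriori})\newline
$\bullet$ a branch of equilibria parametrized by the load loses neither regularity nor invertibility (Corollary \ref{c:branch})\\ \hline
$\om$ and $\om^*$ strictly\newline star-shaped &
$\bullet$ these bounds hold with no assumption on the energy\newline
$\bullet$ a classical equilibrium exists for \emph{every} $\varphi$ (Theorem \ref{t:exist})\\ \hline
\end{tabular}
\medskip

The theory of Ball \cite{Ball77} provides energy minimizers for large data. It does not say that they are smooth, that they solve the Euler--Lagrange equations, or that their Jacobians are bounded away from zero: see \cite[Problems 3, 5 and 6]{Ball02}. Classical equilibria have been obtained near homogeneous states by the implicit function theorem \cite{Valent}, and in symmetric situations, such as the twist maps of an annulus found by Post and Sivaloganathan \cite{PS}. Healey and Simpson \cite{HS} and Healey and Rosakis \cite{HR} constructed global branches of classical solutions. In the absence of a priori estimates, however, such a branch may become singular before a given load is reached. To our knowledge, Theorem \ref{t:exist} is the first existence theorem for \eqref{el}, without smallness or symmetry, for a frame-indifferent $W$ that tends to $+\infty$ whenever $\det F\to0+$.

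For the energies considered here, Bauman, Owen and Phillips \cite{BOP} proved that $C^{1,\beta}$ weak equilibria are smooth and have positive Jacobian in the interior. They also discovered maximum principles for the two functions
\[
d=\det\nabla u,\qquad z=\tfrac12|\nabla u|^2+dh'(d)-h(d).
\]
These reduce the a priori estimate to a bound for the full gradient on $\partial\om$, where only the tangential derivative is prescribed. Bevan and K\"abisch \cite{BK}, whose paper prompted this one, used the monotonicity of $d$ and $z$ to bound the Jacobian of a rotationally symmetric twist map away from zero on the closed annulus. They also gave explicit twist maps which collapse a whole neighbourhood of the inner boundary when compression is not penalized. Theorem \ref{t:apriori} is a quantitative form of their positive result in which no symmetry is assumed. Among recent works, \cite{BKV} exploits a hidden convexity which is available when the pressure varies moderately, and \cite{GT1} treats interior regularity for conformally invariant energies. The singular minimizer $\R^2\to\R^6$ of \cite{GT2} shows that polyconvexity alone does not give regularity in two variables.

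The new ingredient is a pointwise identity, Lemma \ref{l:identity}. We foliate a collar of $\partial\om^*$ by parallel curves, and let $e$ be the unit tangent to their preimages under $u$. Multiplying the equations by $\nabla^2u(e,e)$ gives a sum of squares, a sum of null Lagrangians and lower order terms. The pressure $h'(d)$, which spoils the usual estimate for second derivatives, does not appear as a coefficient, and the boundary terms are compatible with the displacement condition. Geometrically, this variation moves the preimages of straight lines by curve shortening flow.

In Section \ref{s:second} the identity yields an estimate which just fails to bound $\nabla u$. The gap is closed in Section \ref{s:point} by a logarithmic argument in the spirit of \cite{BG}. If $\max W(\nabla u)\approx\Lambda^2$, then the second derivatives decay within $o(\Lambda^2)$ dyadic scales of the boundary, and this leaves too few scales for the energy density to reach the size $\Lambda^2$. Existence is deduced in Section \ref{s:exist}.

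We do not prove that the equilibria so obtained minimize $I$, and we do not treat weaker penalties such as $h(d)=-\log d$. Star-shapedness is used only to bound the energy and to start the continuation.

\subsection{Notation}

We write $\1$ for the identity matrix, $J$ for the rotation through $\pi/2$, and $a^\pm=\max\{\pm a,0\}$. Points of $\om$ are denoted by $x$ and points of $\om^*$ by $y$, and functions are carried from one domain to the other by $y=u(x)$, so that $\mathrm dy=d\dd x$. The symbols $\nabla$ and $\Delta$ refer to $x$, as does the bracket $\{a,b\}=\partial_1a\,\partial_2b-\partial_2a\,\partial_1b$. We write $a\lesssim b$ or $a=O(b)$ for inequalities with a constant $C$ that depends only on the objects $\om,h,\cK,E$ of Theorem \ref{t:apriori}, and $a\approx b$ for two-sided inequalities.

\section{Classical equilibria and their stress tensors}\label{s:stress}

We assume throughout that
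\begin{itemize}
\item[(H1)] $h\in C^\infty((0,\infty))$, $h\ge0$ and $h''>0$;
\item[(H2)] for some $s>2$, $d^{s+2}h''(d)$ has a finite positive limit as $d\to0+$;
\item[(H3)] for some $q\ge2$, $d^{2-q}h''(d)$ lies between two positive constants for $d\ge1$.
\end{itemize}
A smooth domain is \emph{strictly star-shaped} if, after a translation, the position vector points strictly outwards at every boundary point. The two main results are as follows.

\begin{theorem}\label{t:apriori}
Let $\om\subset\R^2$ be a bounded smooth domain, let $\cK$ be a set of orientation-preserving embeddings of $\overline\om$ which is compact in $C^\infty$, and let $E>0$. There are constants $c>0$ and $C_j$ such that every classical equilibrium $u$ with data in $\cK$ and $I(u)\le E$ satisfies
\[
\det\nabla u\ge c\ \text{ on }\overline\om,\qquad \|u\|_{C^j(\overline\om)}\le C_j\quad(j=1,2,\dots).
\]
\end{theorem}

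\begin{theorem}\label{t:exist}
Let $\om$ and $\om^*$ be bounded, smooth and strictly star-shaped, and let $\varphi:\partial\om\to\partial\om^*$ be a smooth orientation-preserving diffeomorphism. Then there is a smooth diffeomorphism $u:\overline\om\to\overline{\om^*}$ which solves \eqref{el}. The set of all classical equilibria with these boundary values is compact in $C^\infty(\overline\om;\R^2)$.
\end{theorem}

Until the end of Section \ref{s:point}, $u$ is as in Theorem \ref{t:apriori}. Let $F=\nabla u$ and
\[
p=h'(d),\quad f=dh'(d)-h(d),\quad P=d^2h''(d),\quad z=\tfrac12|F|^2+f,\quad \cW=|F|^2+P .
\]
Integration of (H2) and (H3) shows that $f\approx dp\approx d^q$ for large $d$, that
\begin{equation}\label{limits}
-p\approx d^{-s-1},\qquad \frac hf\to-\frac1{s+1},\qquad \frac h{dp}\to-\frac1s,\qquad\frac fP\to-\frac1s\qquad\text{as }d\to0+,
\end{equation}
and that
\begin{equation}\label{sizes}
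P\approx1+h\approx1+|f|\approx d^{-s}+d^q,\qquad 1+W(F)\approx\cW\lesssim1+z^++f^- .
\end{equation}
By Piola's identity, the Euler--Lagrange equations are
\begin{equation}\label{el2}
\Delta u=-\cof F\,\nabla p=-\nabla_yf .
\end{equation}
As is well known, they imply that the energy-momentum tensor and the Cauchy stress,
\[
T=z\1-\cof(F^TF),\qquad \Sigma=\frac{FF^T}d+p\1,
\]
satisfy $\Div_xT=0$ and $\Div_y\Sigma=0$. Note that $|T|+d|\Sigma|\lesssim\cW$. If we regard $y$ as a complex variable and put
\[
\varpi=\tfrac12\tr\Sigma,\qquad\sigma=\tfrac12(\Sigma_{11}-\Sigma_{22})-i\Sigma_{12},\qquad K=\frac{|F|^2}{2d},
\]
then, since $FF^T/d$ has determinant one,
\begin{equation}\label{cauchy}
\partial_{\bar y}\sigma+\partial_y\varpi=0,\qquad K=\sqrt{1+|\sigma|^2}=\frac{z-f}d,\qquad\varpi=K+p=\frac{z+h}d .
\end{equation}

\subsection{Adapted frames and maximum principles}

Let $\tau=(\cos\vartheta,\sin\vartheta)$ be a smooth unit vector field on part of $\overline{\om^*}$, and let $\nu=J\tau$. Define $e=F^{-1}\tau/|F^{-1}\tau|=(\cos\theta,\sin\theta)$ and $n=Je$. Then
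\begin{equation}\label{frame}
Fe=\lambda\tau,\qquad Fn=\gamma\tau+\mu\nu,\qquad \lambda,\mu>0,\qquad d=\lambda\mu .
\end{equation}
Subscripts $e$ and $n$ denote directional derivatives. We write $u_{en}=\nabla^2u(e,n)$, $u^\tau_{en}=\tau\cdot u_{en}$, and so on. The derivatives of a function $a$ with respect to $y$ are
\[
\partial_\tau a=a_e/\lambda,\qquad\partial_\nu a=(\lambda a_n-\gamma a_e)/d .
\]

Only two kinds of frame are used. In a \emph{constant frame}, $\tau$ is constant. The \emph{boundary frame} is given by $\nu=\nabla_y\ell$, where $\ell=\operatorname{dist}(y,\partial\om^*)$, on a collar $\{\ell<2\ell_0\}$ whose width depends only on $\cK$. In both cases $\partial_\nu\vartheta=0$ and $\kappa:=\partial_\tau\vartheta$ is bounded. On $\partial\om$, in the boundary frame, $e$ is the unit tangent, $n$ is the inner normal, and $\lambda,\theta,\vartheta$ are smooth functions determined by the data. Moreover
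\begin{equation}\label{tractions}
Tn=\lambda\gamma\,e+(z-\lambda^2)n,\qquad\Sigma\nu=\frac\gamma\lambda\,\tau+\Big(p+\frac\mu\lambda\Big)\nu .
\end{equation}

Differentiation of \eqref{frame} in any direction $a$ gives
\begin{equation}\label{structure}
\begin{aligned}
u^\tau_{ea}&=\lambda_a-\gamma\theta_a,&\qquad u^\tau_{na}&=\gamma_a+\lambda\theta_a-\mu\vartheta_a,\\
u^\nu_{ea}&=\lambda\vartheta_a-\mu\theta_a,&u^\nu_{na}&=\mu_a+\gamma\vartheta_a,
\end{aligned}
\end{equation}
and hence
\begin{equation}\label{da}
d_a=\mu u^\tau_{ea}-\gamma u^\nu_{ea}+\lambda u^\nu_{na}.
\end{equation}
By \eqref{el2}, $\nabla f=-F^T\Delta u$. It follows that
\begin{equation}\label{dz}
\begin{gathered}
z_e=u_n\cdot u_{en}-u_e\cdot u_{nn},\qquad z_n=u_e\cdot u_{en}-u_n\cdot u_{ee},\\
\Delta z=|\nabla^2u|^2-|\Delta u|^2=2\big(|u_{en}|^2-u_{ee}\cdot u_{nn}\big).
\end{gathered}
\end{equation}
The next lemma is due to Bauman, Owen and Phillips \cite{BOP}. We include the short proof.

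\begin{lemma}\label{l:max}
The maximum of $z$ and the minimum of $d$ are attained on $\partial\om$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $u$. At a given point choose a constant frame with $\gamma=0$. The $\tau$-component of \eqref{el2}, together with \eqref{da} and \eqref{dz}, gives
\[
(1+\mu^2h'')u^\tau_{ee}+(1+\lambda^2h'')u^\tau_{nn}=-\lambda h''z_e .
\]
Thus $u^\tau_{ee}u^\tau_{nn}\le C|\nabla z|$, and by symmetry the same is true of the $\nu$-components. Hence $\Delta z\ge-C|\nabla z|$, and the maximum principle applies.

Next, \eqref{el2} and Piola's identity give
\[
\Div\big[(\1+h''\cof(F^TF))\nabla d\big]=2(\det F_e+\det F_n).
\]
Up to errors of size $C|\nabla d|$ we have $u_{nn}=-u_{ee}$, $\lambda u^\nu_{en}=-\mu u^\tau_{ee}$ and $\lambda u^\nu_{ee}=\mu u^\tau_{en}$. Up to such errors, both determinants therefore equal $-(\mu/\lambda)\big((u^\tau_{ee})^2+(u^\tau_{en})^2\big)\le0$, and the minimum principle applies.
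\end{proof}

\subsection{Integral estimates}

\begin{lemma}\label{l:rellich}
We have $\int_{\partial\om}(\cW+|p|)\dd\sch^1\le C\int_\om\cW\dd x$, with $C$ independent of $E$.
\end{lemma}

\begin{proof}
Test $\Div_xT=0$ with a smooth field equal to $n$ on $\partial\om$, and $\Div_y\Sigma=0$ with a smooth field equal to $\nu/\lambda$ on $\partial\om^*$. Subtracting and using \eqref{tractions}, we obtain
\[
\int_{\partial\om}\Big(\tfrac12|F|^2+f-p-\lambda^2-\frac\mu\lambda\Big)\dd\sch^1\le C\int_\om\cW\dd x .
\]
Here $\lambda\approx1$. Also $f-p\ge c(P+|p|)-C$, because $-p$ dominates as $d\to0+$ and $f$ dominates as $d\to\infty$.
\end{proof}

In particular, if $T$ and $\Sigma$ are extended by zero, their divergences are measures of bounded mass.

\begin{lemma}\label{l:noatom}
For each $\epsilon>0$ there is $\rho>0$, independent of $u$, such that $\int_{\om\cap B(x,\rho)}\cW\le\epsilon$ for all $x$.
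\end{lemma}

\begin{proof}
Otherwise there is a sequence of equilibria $u_j$ along which $\cW\dd x$ converges weakly-$*$ to a measure $\mathfrak m$ with an atom at some $x_0\in\overline\om$. When extended across $\partial\om$ by means of their data, the $u_j$ are homeomorphisms with bounded Dirichlet integrals, so they are equicontinuous by the Courant--Lebesgue lemma. We may thus assume that $u_j\to u_\infty$ uniformly, and that $z$, $h(d)$ and $\cof(F^TF)$ converge weakly-$*$ to measures $\mathfrak z$, $\mathfrak h\ge0$ and $\mathfrak c\ge0$.

Let $y_0=u_\infty(x_0)$ and $S=u_\infty^{-1}(y_0)$. The set $S$ has zero area, because $\int_S\det\nabla u_j=|u_j(S)|\to0$ while $\int_\om(\det\nabla u_j)^{-s}$ is bounded. We now use the following theorem of De Philippis and Rindler \cite{DR}: if a $2\times2$ matrix-valued measure has a measure as its divergence, then the polar of its singular part has rank at most one. It applies to $\mathfrak z\1-\mathfrak c$, whose density with respect to $\mathfrak m$ is negative definite wherever that of $\mathfrak z$ is negative. Therefore $\mathfrak z(S)\ge0$.

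Let $\eta$ be a cut-off function with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Testing $\Div_y\Sigma$ with $\eta(|y-y_0|/\rho)(y-y_0)$ and using \eqref{cauchy}, we find for each $j$ that
\[
\int_\om\eta\Big(\frac{|u_j-y_0|}\rho\Big)(z+h)\dd x\lesssim\rho+\int_{\{\rho\le|u_j-y_0|\le2\rho\}}\cW\dd x .
\]
Let $j\to\infty$ and then $\rho\to0$. The result is $\mathfrak z(S)+\mathfrak h(S)\le0$, so both terms vanish. Since $\cW\le2z+C(1+h)$, it follows that $\mathfrak m(S)=0$, a contradiction.
\end{proof}

The two terms in $z=\frac12|F|^2+f$ may cancel where $d$ is small. The balance of forces in $\om^*$ prevents this in the mean.

\begin{lemma}\label{l:L2}
We have $\int_\om\cW^2\dd x\lesssim1+\int_\om z^2\dd x$.
\end{lemma}

\begin{proof}
Let $r=2-\frac1{s+1}$, and let $\|\cdot\|$ be the norm of $L^r(\om^*)$. By \eqref{cauchy} and Lemma \ref{l:rellich}, $-\sigma$ is the sum of the Beurling transform of $\varpi$ and the Cauchy transform of a measure of bounded mass. The latter is bounded in $L^r(\om^*)$ because $r<2$. By a theorem of Nazarov and Volberg \cite{NV}, the norm of the Beurling transform on $L^r(\C)$, $1<r\le2$, is at most $2/(r-1)$. Hence
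\[
\|K\|\le\frac{2(s+1)}s\Big\|\frac{z+h}d\Big\|+C .
\]
As $s>2$, we can choose $k'>\frac1{s+1}$ with $2(s+1)k'<s$. By \eqref{limits}, and because $h\lesssim f\le z$ for large $d$, we have $h\le k'f^-+C|z|+Cd$. Since $f^-/d\le K+|z|/d$, the term containing $f^-$ can be absorbed, and $\|f^-/d\|\lesssim1+\|z/d\|$.

Now $d^{1-r}\approx(f^-)^{2-r}$ for small $d$, and $d^{1-r}\lesssim(1+f^-)^{2-r}$ for all $d$. Returning to the variable $x$, we obtain
\[
\int_\om(f^-)^2\dd x\lesssim1+\int_\om|z|^r(1+f^-)^{2-r}\dd x .
\]
Young's inequality and \eqref{sizes} complete the proof.
\end{proof}

\section{An estimate for second derivatives}\label{s:second}

In either kind of frame, define $G\ge0$ by
\[
G^2=|u_{ee}|^2+|u_{en}|^2+h''(d)\,d_e^2 .
\]
From this definition, the formula $z_e=F\cdot F_e+f_e$ and \eqref{dz}, we have
\begin{equation}\label{Gbounds}
|d_e|/d\le G/\sqrt P,\qquad|f_e|\le\sqrt P\,G,\qquad|\nabla z|\lesssim\cW^{1/2}G .
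\end{equation}
Since $\partial_\nu\vartheta=0$, equations \eqref{structure} and \eqref{da} give
\begin{equation}\label{angles}
\partial_\tau\theta=\frac{\kappa\lambda^2-u^\nu_{ee}}d,\qquad
\partial_\nu\theta=\frac{u^\tau_{ee}}d-\frac{\lambda d_e}{d^2},\qquad
\partial_\nu\log\lambda=\frac{u^\tau_{en}}d-\frac{\gamma d_e}{d^2}.
\end{equation}

\begin{lemma}\label{l:identity}
The following identity holds:
\begin{equation}\label{identity}
G^2=\tfrac12\Delta z-\{f,\theta\}-\{d,\vartheta\}+R,\qquad|R|\lesssim|\kappa||F|^2G .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dz}, $u_{ee}\cdot\Delta u=|u_{ee}|^2+|u_{en}|^2-\frac12\Delta z$. On the other hand, \eqref{da} and then \eqref{structure} give
\begin{align*}
u_{ee}\cdot\nabla_yf&=\frac{f_e}d\big(\mu u^\tau_{ee}-\gamma u^\nu_{ee}\big)+\frac{f_n}\mu u^\nu_{ee}
=h''d_e^2-\frac{f_eu^\nu_{en}-f_nu^\nu_{ee}}\mu\\
&=h''d_e^2+\{f,\theta\}-\frac\lambda\mu\{f,\vartheta\}.
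\end{align*}
The two expressions add up to zero by \eqref{el2}, so that
\[
G^2=\tfrac12\Delta z-\{f,\theta\}+\frac\lambda\mu\{f,\vartheta\}.
\]
For any function $a$ we have $\{a,\vartheta\}=-\kappa d\,\partial_\nu a$. Hence, by \eqref{el2} and \eqref{da},
\[
\frac\lambda\mu\{f,\vartheta\}=\kappa\lambda^2(u^\nu_{ee}+u^\nu_{nn}),\qquad
\{d,\vartheta\}=\kappa(\gamma d_e-\lambda d_n)=-\kappa\lambda^2u^\nu_{nn}+O(|\kappa||F|^2G).
\]
The term $u^\nu_{nn}$ cancels from the sum of these two quantities, which is $R$.
\end{proof}

The terms that arise from localizing \eqref{identity} are critical. We absorb them by using the smallness of the energy on small discs, as Struwe \cite{Struwe} does for harmonic maps.

\begin{proposition}\label{p:second}
With $G$ taken in the boundary frame,
\[
\int_\om\Big(\cW^2+\frac{|\nabla z|^2}\cW\Big)\dd x+\int_{\{\ell<\ell_0\}}G^2\dd x\lesssim1 .
\]
\end{proposition}

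\begin{proof}
Choose smooth functions $\eta_0,\eta_1\ge0$ of $y$ with $\eta_0^2+\eta_1^2=1$, such that $\eta_0=1$ on $\{\ell\le\ell_0\}$ and $\eta_0$ is supported in the collar. Let $G_0$ belong to the boundary frame and $G_1$ to a constant frame, and let $(\eta,G)$ be either of the pairs $(\eta_i,G_i)$. We multiply \eqref{identity} by $\eta^2$ and integrate the first three terms on the right by parts.

Boundary terms occur only if $i=0$, and their integrand is $-(\frac12z_n+f\theta_e+d\vartheta_e)$. On $\partial\om$ the derivatives $\lambda_e,\theta_e,\vartheta_e$ are bounded, so \eqref{dz} and \eqref{structure} give $z_n=(\lambda\gamma)_e+O(\cW)$. The boundary terms are therefore bounded, by Lemma \ref{l:rellich}.

For the interior terms, \eqref{Gbounds} and \eqref{angles} give
\[
|\nabla\eta\cdot\nabla z|\lesssim\cW G,\qquad
|f\{\eta,\theta\}|\lesssim P\Big(\lambda^2+G+\frac{\lambda G}{\sqrt P}\Big)\lesssim\cW^2+\cW G,\qquad
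|d\{\eta,\vartheta\}|\lesssim\cW^2 .
\]
Each of these comes with a factor $\eta$. With $\widehat G^2=\eta_0^2G_0^2+\eta_1^2G_1^2$, Young's inequality and Lemma \ref{l:L2} yield
\begin{equation}\label{cacc}
\int_\om\widehat G^2\dd x\lesssim\int_\om\cW^2\dd x\lesssim1+\int_\om z^2\dd x .
\end{equation}

By \eqref{Gbounds}, $|\nabla z|^2\lesssim\cW\widehat G^2$. Given $\epsilon$, choose finitely many smooth functions $\zeta_i(x)$ with $\sum\zeta_i^2=1$ on $\overline\om$, each supported in a disc of the radius given by Lemma \ref{l:noatom}. The embedding $W^{1,1}(\om)\subset L^2(\om)$ and the Cauchy--Schwarz inequality give
\[
\int_\om z^2\dd x\le C\sum_i\Big(\int_\om|\zeta_i||\nabla z|\dd x\Big)^2+C_\epsilon\le C\epsilon\int_\om\widehat G^2\dd x+C_\epsilon .
\]
For small $\epsilon$, this and \eqref{cacc} prove the proposition.
\end{proof}

\section{Pointwise bounds}\label{s:point}

We now work in the boundary frame and use coordinates $(t,\ell)$ on the collar, where $t$ is arclength at the nearest point of $\partial\om^*$. Thus $\partial_\ell=\partial_\nu$, and $\partial_t$ is a multiple of $\partial_\tau$ by a factor $1+O(\ell)$. A level set of $\ell$ is called a \emph{leaf}, and $\|\cdot\|_2$ is the $L^2(\mathrm dt)$ norm on a leaf. The boundary values of $\lambda$ and $\theta$ are $\lambda_0(t)$ and $\theta_0(t)$. The difference $\theta-\theta_0$ is single-valued on the collar.

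Let $\Lambda$ be a sufficiently large number with $\Lambda^2\ge\max\cW$. Fix $\delta$ with $0<2\delta<\frac12-\frac1s$, and put
\[
m=\Lambda^{-2/s}\ge\Lambda^{-1},\qquad N=\Lambda^{2-\delta}.
\]
By \eqref{sizes}, $m\lesssim d\lesssim\Lambda$. In \eqref{el2} the vector $u_{nn}$ is multiplied by the matrix $\1+h''(\cof F\,n)\otimes(\cof F\,n)\ge\1$, and the other terms contain only $u_{ee}$ and $u_{en}$. Hence, in any frame,
\begin{equation}\label{crude}
|\nabla^2u|\le\Lambda^CG .
\end{equation}
By \eqref{structure}, all first derivatives of $z,d,\lambda,\gamma,\mu,\theta$ are then bounded by $\Lambda^C(1+G)$.

Certain derivatives obey much better bounds. Let $g=G/\sqrt d+\Lambda^2$ and $V=F^T\tau=\lambda e+\gamma n$. We claim that
\begin{equation}\label{normal}
|\partial_\ell\theta|\lesssim(m^{-1/2}+\lambda)g,\qquad|\partial_\ell\log\lambda|\lesssim\Lambda g,\qquad|\partial_\ell V|\lesssim\Lambda m^{-1/2}g .
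\end{equation}
The first two bounds follow from \eqref{Gbounds} and \eqref{angles}, since $dP\gtrsim1$. For the third, note that
\[
d\,\partial_\ell V=(\lambda u^\tau_{en}-\gamma u^\tau_{ee})e+(\lambda u^\tau_{nn}-\gamma u^\tau_{en})n,
\]
and that $\lambda u^\tau_{nn}=-\lambda u^\tau_{ee}-f_e$ by \eqref{el2}. At points where $|\log(\lambda/\lambda_0)|\le1$ we also have
\begin{equation}\label{tangential}
|\partial_t\log(\lambda/\lambda_0)|\lesssim m^{-1/2}g,\qquad|\partial_t\gamma|+|\partial_tV|\lesssim\Lambda^{1/2}g,\qquad|\partial_tz|\lesssim\Lambda^{3/2}g .
\end{equation}
Indeed, $\lambda\approx1$ and $\mu\approx d$ at such points, so these follow from \eqref{structure}, \eqref{Gbounds} and $\lambda_e/\lambda=d_e/d-\mu_e/\mu$. The terms containing $\kappa$ are covered by the summand $\Lambda^2$ in $g$.

\subsection{Decay of second derivatives near the boundary}

Define
\[
D(\ell)=\|g(\cdot,\ell)\|_2^2,\qquad\cD(\ell)=\int_0^\ell D(\ell')\dd\ell',\qquad A(\ell)=\int_0^\ell\Big(\frac{\ell'}\ell\Big)^{1/3}D(\ell')\dd\ell' .
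\]
By the Cauchy--Schwarz inequality and \eqref{normal},
\begin{equation}\label{hardy}
\Big\|\int_0^{\ell'}g\Big\|_2^2+\Lambda^{-2}\big\|\log(\lambda/\lambda_0)(\cdot,\ell')\big\|_2^2\lesssim\ell^{1/3}\ell'^{\,2/3}A(\ell)\qquad(\ell'\le\ell),
\end{equation}
where the integral of $g$ is taken with $t$ fixed. Call a leaf \emph{good} if $|\log(\lambda/\lambda_0)|\le1$ on all of it, and \emph{bad} otherwise. We apply the inequality $\|w\|_\infty^2\lesssim\|w\|_2(\|w\|_2+\|\partial_tw\|_2)$ to $w=\min\{|\log(\lambda/\lambda_0)|,1\}$. By \eqref{tangential}, \eqref{hardy} and $w\le g$,
\begin{equation}\label{bad}
\Lambda^2m^{-1}\ell^{1/3}\ell'^{\,2/3}A(\ell)D(\ell')\gtrsim1\qquad\text{if the leaf }\ell'\le\ell\text{ is bad.}
\end{equation}

\begin{lemma}\label{l:decay}
There is $\ell_1=\Lambda^{-C}$ such that $\cD(\ell)\lesssim\ell^{1/(2N)}$ for $0<\ell\le\ell_1$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Substituting \eqref{structure} into the last formula of \eqref{dz}, we find that
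\[
\tfrac12\Delta z=-\{\lambda,\gamma\}-\{\tfrac12|F|^2,\theta\}
\]
up to terms containing a factor $\nabla\vartheta$. Thus \eqref{identity} becomes
\begin{equation}\label{darboux}
G^2=-\{z,\theta\}-\{\lambda,\gamma\}+O\big(|\kappa|\Lambda^C(1+G)\big).
\end{equation}
We replace $\theta$ by $\theta-\theta_0$ and $\lambda$ by $\lambda-\lambda_0$, at the cost of an error $\Lambda^C(1+G)$, and integrate between the boundary and the leaf $\ell$. The boundary contributes nothing. By Proposition \ref{p:second}, the errors contribute at most $\Lambda^C\sqrt\ell$. So, for a suitable $\ell_1=\Lambda^{-C}$, we have $\cD(\ell_1)\lesssim1$ and
\begin{equation}\label{flux}
\cD(\ell)\le C\big(\|\theta-\theta_0\|_2\|\partial_tz\|_2+\|\lambda-\lambda_0\|_2\|\partial_t\gamma\|_2\big)+\ell^{1/4}\qquad(\ell\le\ell_1),
\end{equation}
where the norms are taken on the leaf $\ell$.

\smallskip\noindent\textbf{Step 2.} Let $a\le\ell_1$. Since $\int_0^aA(\ell)\dd\ell/\ell\le3\cD(a)$, there is $\ell\in[ae^{-N},a]$ with
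\[
A(\ell)+\ell D(\ell)\le\varepsilon:=4\cD(a)/N\lesssim1/N .
\]
This leaf is good, by \eqref{bad}, because $\Lambda^2m^{-1}\varepsilon^2\lesssim\Lambda^{2\delta-1}$. The bad leaves beneath it are few, since \eqref{bad} gives
\[
\int_{\{\ell'\le\ell\ \text{bad}\}}\Big(\frac\ell{\ell'}\Big)^{1/3}\dd\ell'\lesssim\Lambda^2m^{-1}A(\ell)\int_0^\ell\ell^{2/3}\ell'^{\,1/3}D(\ell')\dd\ell'\le\Lambda^2m^{-1}\varepsilon^2\ell .
\]
We have $\lambda\lesssim1$ on good leaves and $\lambda\le\Lambda$ on all leaves. By \eqref{normal} and the Cauchy--Schwarz inequality,
\[
\|\theta-\theta_0\|_2^2\lesssim A(\ell)\int_0^\ell\Big(\frac\ell{\ell'}\Big)^{1/3}\Big(m^{-1}+\max_t\lambda(t,\ell')^2\Big)\dd\ell'\lesssim m^{-1}(1+\Lambda^4\varepsilon^2)\,\varepsilon\ell .
\]
Also $\|\lambda-\lambda_0\|_2^2\lesssim\Lambda^2\varepsilon\ell$, by \eqref{hardy}. In view of \eqref{tangential}, the first term on the right of \eqref{flux} is at most
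\[
C\Lambda^{3/2}m^{-1/2}(1+\Lambda^2\varepsilon)\,\varepsilon\lesssim\frac{\Lambda^{7/2+1/s}}{N^2}\,\cD(a)=\Lambda^{2\delta+1/s-1/2}\,\cD(a).
\]
The last exponent is negative. Hence $\cD(ae^{-N})\le\frac12\cD(a)+a^{1/4}$ when $\Lambda$ is large. Iteration gives $\cD(\ell_1e^{-jN})\lesssim2^{-j}$, and the lemma follows because $\ell_1^{1/N}\approx1$.
\end{proof}

\subsection{Oscillation at a boundary point}

Let $k=1/(s+1)$, and let $\varrho\in(0,\frac12)$ be the number which Lemma \ref{l:beltrami} in the Appendix associates with $k$. Fix a small $\rho_0>0$ and put $\rho_j=\rho_0\varrho^j$. Given $y_0\in\partial\om^*$, let $B_j$ be the half-disc with centre $y_0$ and radius $\rho_j$ in the coordinates $(t,\ell)$. We write $a_j$ for the mean of a function $a$ over $B_j$, and $\omega_j(a)$ for the root mean square of $a-a_j$ over $B_j$. The corresponding oscillation over the diameter of $B_j$ is $\omega_j'(a)$. The symbol $o(\cdot)$ refers to the limit $\Lambda\to\infty$ with $\rho_0$ fixed, and is uniform in $u$ and $y_0$.

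\begin{lemma}\label{l:osc}
We have $\sum_j\omega_j(z)=o(\Lambda^2)$ and $\sum_j\omega_j'(\gamma/\lambda)=o(\Lambda^2/m)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:decay}, for any given $C$ there is an index $j_*\lesssim N\log\Lambda$ such that
\begin{equation}\label{tail}
\rho_{j_*}\le\ell_1,\qquad\sum_{j>j_*}\Lambda^C\cD(\rho_j)^{1/2}\le1 .
\end{equation}

\noindent\textbf{The first sum.} By \eqref{crude} and Poincar\'e's inequality, \eqref{tail} disposes of the terms with $j>j_*$. For the others we use the reference configuration, where $\int_\om|\nabla z|^2\lesssim\Lambda^2$ by Proposition \ref{p:second}.

Let $x_0=u^{-1}(y_0)$. Since $|F^{-1}|\lesssim\Lambda^2$, the preimage of $B_j$ lies in $U_j=\om\cap B(x_0,R_j)$, where $R_j=C\Lambda^2\rho_j$. For the $O(\log\Lambda)$ indices for which $R_j$ exceeds a small fixed radius, we take $U_j=\om$ instead. The mean of a nonnegative function over $B_j$ is at most $C\Lambda^5$ times its mean over $U_j$. Fix $r>10/\delta$. The Sobolev--Poincar\'e inequality from $W^{1,2r/(r+2)}$ to $L^r$, followed by H\"older's inequality, gives
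\[
\omega_j(z)^2\lesssim\Lambda^{10/r}\int_{U_j}\Big(\frac{|x-x_0|}{R_j}\Big)^{1/r}|\nabla z|^2\dd x,
\]
where the weight is omitted if $U_j=\om$. Summing, we get $\sum_j\omega_j(z)^2\lesssim\Lambda^{2+10/r}\log\Lambda$. Therefore
\[
\sum_{j\le j_*}\omega_j(z)\lesssim\big(N\Lambda^{2+10/r}\big)^{1/2}\log\Lambda=o(\Lambda^2).
\]

\noindent\textbf{The second sum.} On the boundary $\gamma/\lambda=V\cdot n/\lambda_0$, where $n/\lambda_0$ is smooth and $|V|\le\Lambda$. It is therefore enough to estimate $\sum\omega_j'(V)$. The indices with $\rho_j>\ell_1$ contribute $O(\Lambda\log\Lambda)$.

If $\rho_j\le\ell_1$, choose a leaf $\ell\in[\rho_j/2,\rho_j]$ with $\rho_jD(\ell)\lesssim A(\rho_j)$. Suppose that it is good. By \eqref{tangential}, $V$ oscillates by at most $C\Lambda^{1/2}A(\rho_j)^{1/2}$ on the part of the leaf which lies above the diameter of $B_j$. Then \eqref{normal} and \eqref{hardy} give $\omega'_j(V)\lesssim\Lambda m^{-1/2}A(\rho_j)^{1/2}$. If the leaf is bad, then $\Lambda m^{-1/2}A(\rho_j)\gtrsim1$ by \eqref{bad}, and we use $\omega'_j(V)\le\Lambda$. In both cases
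\[
\omega'_j(V)\lesssim\Lambda m^{-1/2}A(\rho_j)^{1/2}+\Lambda^2m^{-1/2}A(\rho_j).
\]
Now $A\le\cD$, and $\sum A(\rho_j)\lesssim\cD(\ell_1)\lesssim1$ over these indices. With \eqref{tail} we obtain
\[
\sum_j\omega_j'(V)\lesssim\Lambda m^{-1/2}j_*^{1/2}+\Lambda^2m^{-1/2}\lesssim\Lambda^2m^{-1/2}=o(\Lambda^2/m).\qedhere
\]
\end{proof}

The first of these bounds controls $z$. It leaves open the possibility that a large shear and a large compression cancel in $z$. In that regime the Cauchy stress turns out to obey a uniformly elliptic equation, whose boundary data are controlled by the second bound.

\begin{proof}[Proof of Theorem \ref{t:apriori}]
In Steps 1--3 we take $\Lambda^2=\max\cW$, suppose that $\Lambda\to\infty$ along a sequence of equilibria, and reach a contradiction. The constants $C$ in these steps do not depend on $\rho_0$, nor on the parameter $\epsilon$ of Step 3.

\smallskip\noindent\textbf{Step 1.} By Proposition \ref{p:second}, $|z_0|\lesssim\rho_0^{-2}$. Since $|z_{j+1}-z_j|\lesssim\omega_j(z)$, Lemma \ref{l:osc} gives
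\begin{equation}\label{zsmall}
\sup_j|z_j|=o(\Lambda^2).
\end{equation}
As $y_0$ was arbitrary, $z=o(\Lambda^2)$ on the boundary, and by Lemma \ref{l:max}, $z^+=o(\Lambda^2)$ everywhere. By \eqref{sizes} we must have $\max f^-\approx\Lambda^2$, that is, $\min d\approx m$. Using Lemma \ref{l:max} again, we now take $y_0$ to be a boundary point at which $d$ is least. With $\Pi=\Lambda^2/m$, it follows from \eqref{limits}, \eqref{cauchy} and $f\le z$ that
\begin{equation}\label{psizes}
-p(y_0)\approx\Pi,\qquad p^+=o(\Pi),\qquad|\Sigma|\lesssim p^-+o(\Pi)\lesssim\Pi .
\end{equation}

\noindent\textbf{Step 2.} Rotate the $y$-plane so that $\tau(y_0)=(1,0)$. By \eqref{cauchy} there is a complex function $w$ on $B_0$ with $w_y=\sigma$ and $w_{\bar y}=-\varpi$, and
\[
w_{\bar y}=-k\sqrt{1+|w_y|^2}-b,\qquad b:=\varpi-kK=(1-k)\frac{z+h}d+kp .
\]
Also $\operatorname{Im}\partial w/\partial y_1=-\Sigma_{12}$. On $B_j$, passing to the variable $t+i\ell$ changes the derivatives of $w$ by $O(\rho_j\Pi)$. On the diameter of $B_j$ we have $\Sigma_{12}=\gamma/\lambda+O(\rho_j\Pi)$, by \eqref{tractions}. Lemma \ref{l:beltrami}, rescaled to $B_j$, therefore gives
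\begin{equation}\label{step}
\omega_{j+1}(\Sigma)\le\tfrac14\omega_j(\Sigma)+C\big(\omega_j(b)+\omega_j'(\gamma/\lambda)+\rho_j\Pi\big).
\end{equation}

Regard $d$ as a function of $p$, and let $\Phi_j(p)$ be the expression for $b$ with $z$ replaced by its mean $z_j$. Then
\[
\omega_j(b)\le\omega_j(\Phi_j(p))+\frac Cm\omega_j(z),\qquad\Phi_j'(p)=k+(1-k)\frac{f-z_j}P .
\]
Our choice of $k$ means that $k-(1-k)/s=0$. So \eqref{limits}, \eqref{zsmall} and \eqref{psizes} show that, on the range of $p$ and uniformly in $j$,
\begin{equation}\label{Phi}
\Phi_j=o(\Pi),\qquad\text{and}\qquad\Phi_j'=o(1)\ \text{ on }\{p\le-\epsilon\Pi/4\}\ \text{ for each fixed }\epsilon>0 .
\end{equation}

\noindent\textbf{Step 3.} Let $M_j$ be the root mean square of $p$ over $B_j$. Since $\int|p|\dd y\lesssim1$, we have $M_0=o(\Pi)$, whereas $M_j\to|p(y_0)|\approx\Pi$ as $j\to\infty$. For a small fixed $\epsilon$ there is thus a last index $i$ with $M_i\le\epsilon\Pi$.

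If $j>i$, then either $\omega_j(p)\ge\epsilon\Pi/2$ or $p_j\le-\epsilon\Pi/2$. In the second case \eqref{Phi} gives $|\Phi_j(p)-\Phi_j(p_j)|\le o(1)|p-p_j|$ on the whole range of $p$. In the first case we simply use $\Phi_j=o(\Pi)$. Either way,
\[
\omega_j(\Phi_j(p))\le o(1)\,\omega_j(p).
\]
Moreover $\omega_j(p)\lesssim\omega_j(\Sigma)$, because $p=\varpi-\sqrt{1+|\sigma|^2}$ is a Lipschitz function of $\Sigma$. For large $\Lambda$ and $j>i$, \eqref{step} thus becomes
\[
\omega_{j+1}(\Sigma)\le\tfrac12\omega_j(\Sigma)+C\Big(\frac{\omega_j(z)}m+\omega_j'(\gamma/\lambda)+\rho_j\Pi\Big).
\]
By \eqref{psizes} and the choice of $i$, $M_{i+1}+\omega_{i+1}(\Sigma)\le(C\epsilon+o(1))\Pi$. Summing over $j>i$ and using Lemma \ref{l:osc}, we arrive at
\[
|p(y_0)|\le M_{i+1}+C\sum_{j>i}\omega_j(\Sigma)\le\big(C\epsilon+C\rho_0+o(1)\big)\Pi .
\]
This contradicts \eqref{psizes} if $\epsilon$ and $\rho_0$ are small. Hence $\max\cW\lesssim1$, which bounds both $|\nabla u|$ and $1/\det\nabla u$.

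\smallskip\noindent\textbf{Step 4.} We may now take $\Lambda$ to be a fixed large constant, so that $G\approx|\nabla^2u|$ by \eqref{crude}. By Lemma \ref{l:decay}, the integral of $|\nabla^2u|^2$ over the set of points within distance $\rho$ of $\partial\om$ is at most $C\rho^\alpha$, for some $\alpha>0$. On a disc $B(x,\rho)\subset\om$ we use \eqref{darboux} in a constant frame, where it has no error term. Green's theorem and Poincar\'e's inequality on the circle give
\[
\int_{B(x,\rho)}|\nabla^2u|^2\lesssim\rho\int_{\partial B(x,\rho)}|\nabla^2u|^2\dd\sch^1,
\]
and this differential inequality yields power decay in the interior. Together, the two estimates give $\int_{\om\cap B(x,\rho)}|\nabla^2u|^2\lesssim\rho^\alpha$ for all $x$ and $\rho$, with a smaller $\alpha>0$. By Morrey's lemma, $\nabla u$ is bounded in $C^{\alpha/2}(\overline\om)$. Finally,
\begin{equation}\label{LH}
D^2W(F)[a\otimes\xi,a\otimes\xi]=|a|^2|\xi|^2+h''(d)(a\cdot\cof F\,\xi)^2\ge|a|^2|\xi|^2,
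\end{equation}
so the Schauder estimates for the Dirichlet problem for strongly elliptic systems \cite{ADN} bound all higher derivatives.
\end{proof}

\section{Existence of classical equilibria}\label{s:exist}

We first note a consequence of Theorem \ref{t:apriori} which holds on every smooth domain. It applies, for example, when the boundary of a twisted annulus is displaced in an arbitrary, asymmetric way.

\begin{corollary}\label{c:branch}
Let $\varphi_t$, $0\le t\le t_*$, be a smooth path of orientation-preserving embeddings of $\overline\om$. Let $u_t$, $0\le t<t_*$, be classical equilibria with data $\varphi_t$ which form a $C^1$ path in $C^2(\overline\om;\R^2)$. Then the $u_t$ are bounded in every $C^j(\overline\om)$ and their Jacobians are bounded away from zero. In particular, along a sequence $t\to t_*$ they converge to a classical equilibrium with data $\varphi_{t_*}$.
\end{corollary}

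\begin{proof}
We have $DW(F)n=\lambda\Sigma\nu$ on $\partial\om$. By \eqref{tractions} and Lemma \ref{l:rellich},
\[
\frac{\mathrm d}{\mathrm dt}I(u_t)=-\int_{\partial\om}\lambda\,\Sigma\nu\cdot\partial_t\varphi_t\dd\sch^1\le C(1+I(u_t)).
\]
Gronwall's lemma bounds the energy, and Theorem \ref{t:apriori} applies.
\end{proof}

To pass turning points we need an energy bound for all equilibria. It comes from the identity with which Knops and Stuart \cite{KS} proved uniqueness for affine data. The second assertion below is their theorem.

\begin{lemma}\label{l:energy}
Suppose that $\om$, and $\varphi(\om)$ for each $\varphi\in\cK$, are strictly star-shaped with respect to the origin. Then the energies of the classical equilibria with data in $\cK$ are bounded. If $\varphi$ is the identity on $\partial\om$, then the identity is the only classical equilibrium.
\end{lemma}

\begin{proof}
Test $\Div_y\Sigma=0$ with $y$ and $\Div_xT=0$ with $x$. Since $d\tr\Sigma-\tr T=2W(F)$, \eqref{tractions} gives
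\[
2I(u)=\int_{\partial\om}\Big[b\Big(p+\frac\mu\lambda\Big)-a(z-\lambda^2)+\gamma(\lambda x\cdot e-\varphi\cdot\tau)\Big]\dd\sch^1,
\]
where $a=-x\cdot n$ and $b=-\lambda\varphi\cdot\nu$ lie between positive constants. The integrand is at most $bp-af-\frac a2|F|^2+C(1+|F|)$. This is bounded above, because $bp-af\to-\infty$ both as $d\to0+$ and as $d\to\infty$.

If $\varphi$ is the identity, then $a=b$, $\lambda=1$ and $\mu=d$, and the integrand equals
\[
a\Big[1+h(d)+(1-d)h'(d)-\tfrac12(d-1)^2-\tfrac12\gamma^2\Big]\le aW(\1).
\]
Hence $I(u)\le|\om|W(\1)$. But $I(u)\ge|\om|W(\1)+\frac12\int_\om|F-\1|^2$ by Jensen's inequality, so $F=\1$.
\end{proof}

The continuation argument which follows is standard; compare \cite{HR}.

\begin{proof}[Proof of Theorem \ref{t:exist}]
\textbf{Step 1.} After translations, both domains are strictly star-shaped with respect to the origin. Write the points of $\partial\om$ as $R(\alpha)e^{i\alpha}$ and their images under $\varphi$ as $R^*(\alpha)e^{i\psi(\alpha)}$, where $\psi'>0$ and $\psi(\alpha)-\alpha$ is periodic. Linear interpolation between $(R,\alpha)$ and $(R^*,\psi)$ joins the identity to $\varphi$ through embeddings of $\partial\om$ with strictly star-shaped images. By the isotopy extension theorem, these are the boundary values of a smooth path $\varphi_t$, $0\le t\le1$, of embeddings of $\overline\om$.

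Lemma \ref{l:energy} and Theorem \ref{t:apriori} apply with $\cK=\{\varphi_t\}$. They prove the compactness assertion. They also provide an $M$ such that every classical equilibrium with data in $\cK$ lies in the bounded open set
\[
\mathcal U=\Big\{v\in C^2(\overline\om;\R^2):\ \|v\|_{C^2}<M,\ \min_{\overline\om}\det\nabla v>1/M\Big\}.
\]

\noindent\textbf{Step 2.} For $v\in\overline{\mathcal U}$ let $(L_vu)^i=\sum_{j,k,l}W_{F_{ij}F_{kl}}(\nabla v)\,\partial_j\partial_lu^k$. The coefficients are bounded in $C^1$ and satisfy \eqref{LH}. By G\aa rding's inequality and Schauder theory, there is $\Theta>0$ such that the problem
\[
L_vu-\Theta u=-\Theta v\ \text{ in }\om,\qquad u=\varphi_t\ \text{ on }\partial\om
\]
always has a unique solution $u=\Psi_t(v)$, and these solutions are bounded in $C^{2,1/2}(\overline\om)$. So $\Psi:[0,1]\times\overline{\mathcal U}\to C^2(\overline\om;\R^2)$ is continuous and compact. The fixed points of $\Psi_t$ are smooth, by Schauder theory, and are precisely the classical equilibria with data $\varphi_t$. None lies on $\partial\mathcal U$, so the Leray--Schauder degree of $v\mapsto v-\Psi_t(v)$ on $\mathcal U$ does not depend on $t$.

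By Lemma \ref{l:energy}, the only fixed point of $\Psi_0$ is the identity map. Since its second derivatives vanish, a fixed vector $\phi$ of the derivative of $\Psi_0$ there solves $L_{\mathrm{id}}\phi=0$ with $\phi=0$ on $\partial\om$. This system has constant coefficients and is strongly elliptic, so $\phi=0$. The degree is therefore $\pm1$, and $\Psi_1$ has a fixed point.
\end{proof}

\section*{Appendix}

Here we prove the estimate used in \eqref{step}. It is a boundary version of the comparison with an autonomous Beltrami equation employed in \cite{ACFJK}. Let $\zeta=t+i\ell$ and $B^+_\rho=\{|\zeta|<\rho,\ \ell>0\}$. Let $\omega(\cdot\,;\rho)$ denote the root mean square oscillation over $B_\rho^+$, and $\omega'$ that over the diameter $(-1,1)$.

\begin{lemma}\label{l:beltrami}
For each $k\in(0,1)$ there are $\varrho\in(0,\frac12)$ and $C$, depending only on $k$, with the following property. Let $H:\C\to\C$ be $k$-Lipschitz, and let $w\in C^1(\overline{B_1^+};\C)$ satisfy $w_{\bar\zeta}=H(w_\zeta)+b$ in $B_1^+$ and $\operatorname{Im}\partial_tw=\beta$ on the diameter. Then
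\[
\omega(\nabla w;\varrho)\le\tfrac14\,\omega(\nabla w;1)+C\big(\omega(b;1)+\omega'(\beta)\big).
\]
\end{lemma}

\begin{proof}
Let $b_0$ and $\beta_0$ be the means of $b$ and $\beta$, and put $w_1=w-i\int_0^t(\beta-\beta_0)$. Given $\psi\in L^2(B_1^+)$, extend it by $\psi(\bar\zeta)=\overline{\psi(\zeta)}$ and then by zero, and let $\phi$ be its Cauchy transform. Then $\phi$ has real trace on the real axis, $\phi_{\bar\zeta}=\psi$, and $\|\phi_\zeta\|_{L^2(B_1^+)}\le\|\psi\|_{L^2(B_1^+)}$, because the Beurling transform is an isometry of $L^2(\C)$. Hence
\[
\psi\mapsto(w_1)_{\bar\zeta}-H\big((w_1)_\zeta-\phi_\zeta\big)-b_0
\]
is a contraction of $L^2(B_1^+)$. At its fixed point, $v=w_1-\phi$ satisfies $v_{\bar\zeta}=H(v_\zeta)+b_0$, the trace of $\operatorname{Im}v$ on the diameter is affine with slope $\beta_0$, and
\begin{equation}\label{compare}
\|\nabla v-\nabla w\|_{L^2(B_1^+)}\le C\big(\omega(b;1)+\omega'(\beta)\big).
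\end{equation}
By the trace and Poincar\'e inequalities, $\beta_0$ differs from the mean of $\operatorname{Im}\partial_tv$ by at most $C\omega(\nabla v;1)$. Thus there is a constant $c$ with $\operatorname{Im}c=\beta_0$ and $\|\partial_tv-c\|_{L^2(B_1^+)}\le C\omega(\nabla v;1)$.

For small real $a\ne0$, the function $Q=a^{-1}\big(v(\cdot+a)-v\big)-c$ satisfies $|Q_{\bar\zeta}|\le k|Q_\zeta|$ and is real on the diameter. It therefore extends by reflection to a quasiregular map of $B(0,3/4)$. By the interior H\"older estimate for such maps \cite{AIM}, there is $\alpha=\alpha(k)>0$ with
\[
[Q]_{C^\alpha(B(0,1/2))}\le C\|Q\|_{L^2(B(0,3/4))}\le C\omega(\nabla v;1).
\]
Letting $a\to0$, we obtain the same bound for $\partial_tv$ on $B_{1/2}^+$. Since $\partial_tv=v_\zeta+H(v_\zeta)+b_0$ and $k<1$, the full gradient $\nabla v$ is a Lipschitz function of $\partial_tv$. Hence $\omega(\nabla v;\varrho)\le C\varrho^\alpha\omega(\nabla v;1)$. It remains to choose $\varrho$ with $C\varrho^\alpha\le\frac14$ and to apply \eqref{compare}.
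\end{proof}

\end{document}
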